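# An exact formula for the law of the KPZ sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** The KPZ sheet is the logarithm of the fundamental solution $Z(x,y)$ of the stochastic heat equation at a fixed time $t$. Shift invariance reduces its joint law at crossing pairs of endpoints to the law of one solution, but does not reach other pairs. We compute all mixed moments of $Z$ on a finite grid after damping by $\exp(-\sum f_ig_jZ(x_i,y_j))$. The answer is an absolutely convergent series of Mellin–Barnes integrals when the width and height of the grid sum to less than $t$. For every other grid it is an explicit limit of such series. The damped moments sum to the joint Laplace transform, so they give all finite-dimensional distributions of the KPZ sheet at every finite time.

## 1. Introduction

Fix $t>0$ and a space-time white noise $\xi$. Start the stochastic heat equation
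$$\partial_s\mathcal Z=\tfrac12\partial_y^2\mathcal Z+\xi\mathcal Z$$
from a unit mass at $x$, and let $Z(x,y)$ be the solution at time $t$ and position $y$. One noise drives all these solutions, and $Z$ is a positive continuous random function on $\mathbb R^2$ [AJRS]. Its logarithm is the **KPZ sheet**. By linearity, the sheet encodes the joint law at time $t$ of the KPZ equation run from all initial conditions.

Three kinds of exact information about $Z$ are available.

- (I) The Laplace transform of a single value $Z(x,y)$ is a Fredholm determinant [ACQ, SS].
- (II) Say that $(x,y)$ and $(x',y')$ cross if $(x-x')(y-y')\le0$. If the pairs $(x_l,y_l)$ all cross, then $(Z(x_l,y_l))_l$ has the law of $(Z(0,y_l-x_l))_l$. This is shift invariance [BGW, D, G].
- (III) Mixed moments are nested contour integrals [BC14, BW]. However, $\mathbb EZ^N$ grows like $e^{tN^3/24}$, so the moment series for the Laplace transform diverges.

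None of these gives the joint law of two values that do not cross. This paper computes the joint law of any finite set of values. We start from an elementary substitute for the divergent series in (III).

**Example 1.1.** Let $Y_1,\dots,Y_m\ge0$ be arbitrary random variables with sum $Q$. For $s_1,\dots,s_m\in[0,2]$,
$$\mathbb E e^{-\sum s_lY_l}=\sum_{M\ge0}\frac1{M!}\,\mathbb E\Big[e^{-Q}\Big(\sum_l(1-s_l)Y_l\Big)^M\Big],$$
and the absolute values of the terms sum to at most $1$.

*Proof.* We have $|\sum(1-s_l)Y_l|\le Q$, so Fubini's theorem applies. ∎

Moments therefore determine the law once they are damped by a variable that dominates all the others. We show that for the sheet on a grid, damping by $\sum f_ig_jZ(x_i,y_j)$ is exactly solvable. For two non-crossing pairs, this means damping with all four corners of the rectangle they span.

### 1.1. Notation and definitions

Let $\mathbb N=\{0,1,\dots\}$ and $(a)_n=a(a+1)\cdots(a+n-1)$. For $k$-tuples $U,V\in\mathbb C^k$ and a function $F$ of one variable, set
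$$\Gamma(U,V)=\prod_{a,b}\Gamma(u_a-v_b),\qquad \Gamma(U)=\prod_{a\ne b}\Gamma(u_a-u_b),$$
$$P_U(z)=\prod_a(z-u_a),\qquad F[U]=\prod_aF(u_a),\qquad dU=\frac1{k!}\prod_a\frac{du_a}{2\pi \mathrm i}.$$

Let $s_l$ exchange $z_l$ and $z_{l+1}$. The operators
$$T_lH=H+\frac{z_{l+1}-z_l-1}{z_{l+1}-z_l}\,(s_lH-H)$$
give the standard action of the symmetric group in the degenerate affine Hecke algebra. The operator $T_l$ fixes exactly the functions symmetric in $z_l,z_{l+1}$, and it commutes with multiplication by them.

Let $a=(a_0,a_1,\dots)$ be functions of one variable. For a word $\mathbf i=(i_1,\dots,i_M)$, define $a_{\mathbf i}(z_1,\dots,z_M)$ by
$$a_{\mathbf i}=\prod_l a_{i_l}(z_l)\quad\text{if } i_1\ge\dots\ge i_M,\qquad\qquad a_{s_l\mathbf i}=T_la_{\mathbf i}.$$
Finally, the **nested integral** around $V$ is
$$\oint_VH=\oint\cdots\oint H(z_1,\dots,z_M)\prod_{a<b}\frac{z_b-z_a}{z_b-z_a-1}\prod_l\frac{dz_l}{2\pi \mathrm i}.$$
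Here $z_l$ runs over small circles around the points $v_a+j$, $0\le j<l$, with radii increasing in $l$. It is a finite sum of residues, see (2.1).

### 1.2. The law of the sheet

Fix points $x_p<\dots<x_0$ and $y_0<\dots<y_q$, and positive numbers $f_0,\dots,f_p$ and $g_0,\dots,g_q$. Set
$$\tau=(x_0-x_p)+(y_q-y_0),\qquad z_*=\frac{x_p-y_q}{t},\qquad Q_{ij}=\sum_{i'\ge i,\ j'\ge j}f_{i'}g_{j'}Z(x_{i'},y_{j'}).$$
The $Q_{ij}$ are an invertible linear function of the values of $Z$ on the grid. Define
$$F(u)=e^{tu^3/6-tu/24},\qquad \alpha_i(u)=f_i^u e^{-x_iu^2/2},\qquad \alpha'_j(u)=g_j^ue^{y_ju^2/2}.\tag{1.1}$$

The $k$th term of the series integrates over $k$-tuples $V,W,U_1,\dots,U_p,U'_1,\dots,U'_q$. Write $U_0=U'_0=W$ and $U_{p+1}=U'_{q+1}=V$. Let
$$X=\prod_{i=0}^p\Gamma(U_{i+1},U_i)\frac{\alpha_i[U_i]}{\alpha_i[U_{i+1}]}\ \prod_{i=1}^p\frac1{\Gamma(U_i)},$$
and define $X'$ in the same way from $U'_j$ and $\alpha'_j$. Put $A_i=P_{U_i}$ and $B_j=P_{U'_j}$. For words $\mathbf i\in\{0,\dots,p\}^M$ and $\mathbf j\in\{0,\dots,q\}^M$, define the rational function
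$$I=\oint_V\frac{A_{\mathbf i}B_{\mathbf j}}{\prod_lP_V(z_l)P_W(z_l)},$$
with $I=1$ when $M=0$. Now set
$$\mathcal T_k(\mathbf i,\mathbf j)=\int\frac{F[W]}{F[V]}\,\frac{\Gamma(W,V)}{\Gamma(V,W)\,\Gamma(V)\,\Gamma(W)}\;X\,X'\,I\ \prod_{i=1}^pdU_i\prod_{j=1}^qdU'_j\;dW\,dV.\tag{1.2}$$
For $k=0$ this equals $\mathbf 1(M=0)$.

The coordinates of $V$ and $W$ run upwards along vertical lines with real parts $c_V$ and $c_W$, where
$$c_V<z_*<c_W<c_V+1.\tag{1.3}$$
Choose $c_W-1<c_1<\dots<c_p<c_V$. Each coordinate of $U_i$ runs along the line $\operatorname{Re}u=c_i$ together with a counterclockwise loop. This loop lies in the strip $c_V<\operatorname{Re}u<c_1+1$ and surrounds $W$ and the loop for $U_{i-1}$. The contours for $U'_j$ are chosen likewise.

**Theorem 1.2.** *Suppose that $\tau<t$, and take $c_W>z_*+\tau/t$ in (1.3). For every $M\ge0$ and all words $\mathbf i,\mathbf j$ of length $M$,*
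$$\mathbb E\Big[e^{-Q_{00}}\prod_{l=1}^MQ_{i_lj_l}\Big]=\sum_{k=0}^\infty\mathcal T_k(\mathbf i,\mathbf j).$$
*Moreover, $|\mathcal T_k|\le Ce^{-ck^{5/3}}$ for constants $C,c>0$ that do not depend on $k$.*

The condition $\tau<t$ limits neither the number of points nor the position of the grid. For large $t$ it allows grids much wider than the correlation length $t^{2/3}$. For still wider grids we regularize the Gaussians in (1.1). Let $\mathcal T_k^\theta$ be (1.2) with $\alpha_i,\alpha'_j$ replaced by
$$f_i^ue^{-x_pu^2/2}\big[(1+\tfrac u\theta)e^{-u/\theta}\big]^{\lfloor\theta^2(x_i-x_p)\rfloor},\qquad g_j^ue^{y_qu^2/2}\big[(1+\tfrac u\theta)e^{-u/\theta}\big]^{\lfloor\theta^2(y_q-y_j)\rfloor}.\tag{1.4}$$
These converge to $\alpha_i,\alpha'_j$ as $\theta\to\infty$.

**Theorem 1.3.** *For every grid and every $t>0$, with contours as in (1.3),*
$$\mathbb E\Big[e^{-Q_{00}}\prod_{l=1}^MQ_{i_lj_l}\Big]=\lim_{\theta\to\infty}\sum_{k=0}^\infty\mathcal T^\theta_k(\mathbf i,\mathbf j).$$
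*The series converges absolutely for each large $\theta$.*

Example 1.1 now gives all finite-dimensional distributions.

**Corollary 1.4.** *Let $s_{ij}\ge0$ be arbitrary. Take $g_j=1$ and $f_i=\sigma$ for some $\sigma>\max s_{ij}$. Define $\kappa_{ij}$ by $\sum_{i'\le i,\,j'\le j}\kappa_{i'j'}=1-s_{ij}/\sigma$. If $\tau<t$, then*
$$\mathbb E\exp\Big(-\sum_{i,j}s_{ij}Z(x_i,y_j)\Big)=\sum_{M=0}^\infty\frac1{M!}\sum_{\mathbf i,\mathbf j}\ \prod_{l=1}^M\kappa_{i_lj_l}\ \sum_{k=0}^\infty\mathcal T_k(\mathbf i,\mathbf j),$$
*and the series in $M$ converges absolutely. For $\tau\ge t$, replace the innermost sum by the limit in Theorem 1.3.*

When $p=q=M=0$, Theorem 1.2 is the Fredholm series in (I). In general the case $M=0$ describes one solution, started from $\sum f_i\delta_{x_i}$. It gives the Laplace transform of the sheet only at matrices of rank one. The factor $I$ carries the remaining information about how different solutions are coupled.

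### 1.3. Related work

One-point formulas are also known for a few other initial conditions, see [BCFV]. Replica calculations with several points appear in [PS, CQR] and are not rigorous. Nguyen and Zygouras [NZ] found multipoint formulas for the log-gamma polymer with one source. Dimitrov [Di] treated two points in the stochastic six vertex model and discussed the difficulty of summing such series. At zero temperature, [MQR] gives the law of one solution from general initial data. Wu [W] and Dauvergne and Syed [DS] relate the KPZ sheet to polymers in the KPZ line ensemble. We know of no published formula for its finite-dimensional distributions.

Several of our tools come from earlier work. Proposition 3.1 is a version of the moment formulas of [BW, BK, K] for the beta polymer of [BC17]. We prove it because our boundary conditions differ. The Gamma factors in (1.2) are those of Whittaker processes [O]. Proposition 2.3 is a duality in the spirit of [KN]. The determinantal process in Lemma 3.3 follows ideas of [IS, BG]. The main external input is the convergence of the O'Connell–Yor polymer to the sheet [N, GRSS].

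### 1.4. Organization of the paper

Section 2 is algebraic and produces the factors $X$, $X'$ and $I$. Section 3 builds an approximation of the sheet in which one entry dominates all the others. Its Laplace transform can then be found on a small open set from one-point formulas. Section 4 bounds the terms of the series. In Section 5 we use that bound to leave the small open set and to remove the approximation. Section 6 lists some questions.

## 2. Nested integrals

### 2.1. Path sums

In this section the coordinates of $V$ are distinct modulo $\mathbb Z$. Inside the contours, all functions are analytic except for poles where some $z_l$ is a coordinate of $V$.

**Lemma 2.1.** $\oint_V(T_lH)H'=\oint_VH\,(T_lH')$.

*Proof.* The coefficient in $T_l-1$ cancels the factor $\frac{z_{l+1}-z_l}{z_{l+1}-z_l-1}$. The rest of the kernel is symmetric in $z_l,z_{l+1}$, and the contours of these two variables can be made equal. The integral of $(s_lH-H)H'$ is then symmetric in $H,H'$. ∎

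A **path** from $V$ is a sequence of tuples $S_0=V,S_1,\dots,S_N$ in which each step raises one coordinate by $1$. Let $z_l$ be the value of that coordinate just before step $l$. Since
$$\frac1{P_V(z)}\prod_{a<l}\frac{z-z_a}{z-z_a-1}=\frac1{P_{S_{l-1}}(z)},$$
taking residues in $z_1,z_2,\dots$ gives, for analytic $H$,
$$\oint_V\frac{H}{\prod_lP_V(z_l)}=\sum_{\text{paths}}\frac{H(z_1,\dots,z_N)}{\prod_lP'_{S_{l-1}}(z_l)}.\tag{2.1}$$
For $W=V+d$ with $d\in\mathbb N^k$ and $|d|=N$, define
$$\mathcal K(V,W)=\prod_{a,b}\frac1{(v_a-w_b)_{d_a}}=(-1)^N\prod_{a<b}\frac{w_a-w_b}{v_a-v_b}\prod_{a,b}\frac1{(1+v_a-v_b)_{d_a}}.\tag{2.2}$$
The two expressions agree by the reflection formula. Let $\langle H\rangle_{V,W}$ be the sum in (2.1), restricted to paths ending at $W$ and divided by $(-1)^NN!\,\mathcal K(V,W)$. Let $\Pi_{[a,b]}$ be the average of the operators $T_\pi$ over all permutations $\pi$ of $\{a,\dots,b\}$.

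**Lemma 2.2.** *(i) If $H$ depends only on $z_1,\dots,z_m$ with $m\le N$, then*
$$\frac{N!}{(N-m)!}\langle H\rangle_{V,W}=(-1)^m\oint_VH\prod_{l=1}^m\frac{P_W(z_l)}{P_V(z_l)}.$$
*In particular $\langle1\rangle_{V,W}=1$. For $m>N$ the integral vanishes.*

*(ii) The value of $\Pi_{[a,b]}H$ on a path is the average $\langle H\rangle_{S_{a-1},S_b}$ over steps $a,\dots,b$, with the other steps fixed.*

*Proof.* The product $\prod P_W(z_l)$ vanishes on any path that passes $W$ in some coordinate. It equals $1/\mathcal K(V,W)$ on paths ending at $W$. This proves (i) for $m\ge N$. If $H$ does not depend on $z_m$, then the $z_m$-integrand has no poles outside its contour and equals $1+(m-1-N)/z_m+\cdots$ at infinity. So (i) follows by downward induction.

The function $\Pi_{[a,b]}H$ is symmetric in $z_a,\dots,z_b$. Hence it is constant on paths from $S_{a-1}$ to $S_b$. By (i) and Lemma 2.1 it has the same average as $H$. This is (ii). ∎

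### 2.2. A generating function

Fix integers $r=r_0\ge\dots\ge r_p=0$ and $r'=r'_0\ge\dots\ge r'_q=0$, and let $J=r+r'$. Fix reals $\gamma_1,\dots,\gamma_r,\gamma'_1,\dots,\gamma'_{r'}$ that are distinct modulo $\mathbb Z$. We assume they lie in an interval of length $1/2$ to the left of $\min(z_*,0)-3$. Write $\gamma$ for the list of all $J$ of them. In Sections 2 and 3 we replace $\alpha_i,\alpha_j'$ in (1.1) by
$$\alpha_i(u)=f_i^ue^{-x_pu^2/2}\prod_{e\le r_i}(u-\gamma_e),\qquad \alpha'_j(u)=g_j^ue^{y_qu^2/2}\prod_{e\le r'_j}(u-\gamma'_e).\tag{2.3}$$
Define
$$a_i(z)=\prod_{r_i<e\le r}\frac{z-\gamma_e}{z-\gamma_e+1},\qquad b_j(z)=\prod_{r'_j<e\le r'}\frac{z-\gamma'_e}{z-\gamma'_e+1},$$
so that $a_0=b_0=1$. For a complex matrix $s=(s_{ij})$, set
$$\Xi_m(s)=\sum_{\mathbf i,\mathbf j}a_{\mathbf i}b_{\mathbf j}\prod_{l=1}^ms_{i_lj_l},\qquad \Phi_m(s;V,W)=\frac{(-1)^m}{m!}\oint_V\Xi_m(s)\prod_{l=1}^m\frac{P_W(z_l)}{P_V(z_l)},\qquad\Phi=\sum_{m\ge0}\Phi_m.$$
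We assume that no coordinate of $V$ lies in $\gamma-1-\mathbb N$.

Suppose $W=V+d$ with $|d|=N$. By Lemma 2.1, $\langle a_{\mathbf i}b_{\mathbf j}\rangle_{V,W}$ is unchanged when the two words are permuted together. Trailing zeros in a word can be dropped. So Lemma 2.2(i) gives
$$\Phi(s;V,W)=\langle\Xi_N(\delta_{00}+s)\rangle_{V,W},\tag{2.4}$$
where $\delta_{00}$ is the matrix with a single $1$ at $(0,0)$.

The next proposition expands $\Phi_m$ in products over the coordinates. Let $\Sigma=\sum_a(w_a-v_a)$. For $\nu\in\mathbb N^J$, let $\psi_\nu(u)=\prod_e(u-\gamma_e+1)_{\nu_e}$, where the product is over the whole list $\gamma$.

**Proposition 2.3.** *There are polynomials $c_{m,\nu}(s,\Sigma)$ and a constant $C$, all independent of $k,V,W$, such that*
$$\Phi_m=\sum_{|\nu|\le m}c_{m,\nu}(s,\Sigma)\frac{\psi_\nu[W]}{\psi_\nu[V]},\qquad\sum_\nu|c_{m,\nu}(s,\Sigma)|\le(C\|s\|)^me^{|\Sigma|}.$$

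*Proof.* Let $R=\gamma-1$. Write $\Xi_m=H/\prod_lP_R(z_l)$, where $H$ is a polynomial of degree at most $J$ in each variable. Give a monomial of total degree $e$ the weight $m^e$, and let $\|H\|$ be the weighted sum of the absolute values of the coefficients. The operator $T_l$ differs from $s_l$ by a divided difference, so its norm is at most $1+J/m$. Hence every $T_\pi$ has norm at most $C^m$, and $\|H\|\le(C\|s\|)^mm^{Jm}$.

Evaluate $z_m,z_{m-1},\dots,z_1$ in turn by the residues outside their contours. A finite residue lowers one coordinate of $R$ by $1$, exactly as in (2.1). Let $R'$ be the current tuple. The contribution of $z_l=\infty$ replaces $H$ by
$$\Big(l-1-\Sigma+\sum_eR'_e\Big)[z_l^J]H+[z_l^{J-1}]H.$$
This multiplies the norm by at most $C(m+|\Sigma|)m^{-J}$. It depends on the earlier finite residues only through their number.

Fix the set of variables that take finite residues, and let $j$ be its size. We are left with a polynomial $\tilde H$ in $j$ variables, summed over descending paths from $R$, and
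$$\|\tilde H\|\le(C\|s\|)^m(m+|\Sigma|)^{m-j}m^{Jj}.$$
On paths ending at $R-\nu$ we have $\prod P_W(z_l)/P_V(z_l)=\psi_\nu[W]/\psi_\nu[V]$.

Negating the variables and reversing their order turns descending paths into ascending ones, and permutes the operators $T_l$. By Lemma 2.2(ii), the weighted sum of $\tilde H$ over paths ending at $R-\nu$ is therefore $\pm j!\,\mathcal K(-R,-R+\nu)$ times the value of $\Pi_{[1,j]}\tilde H$ on one such path. That value is at most $C^m\|\tilde H\|$. By (2.2), $|\mathcal K(-R,-R+\nu)|\le C^j/j!^J$.

Now use $m^j/j!\le e^m$, and sum over $\nu$ and over the $2^m$ sets. This gives $\sum_\nu|c_{m,\nu}|\le(C\|s\|)^m(m+|\Sigma|)^m/m!$, which implies the claim. ∎

Suppose $v,w$ lie to the right of all points of $\gamma$, and $\operatorname{Re}(w-v)\le D$ with $D\ge0$. For $|\nu|\le m$,
$$\Big|\frac{\psi_\nu(w)}{\psi_\nu(v)}\Big|\le\prod_{j=1}^m\Big(1+\frac Dj\Big)^J\Big(1+\frac{(\operatorname{Im}w)^2}{j^2}\Big)^{J/2}\le(3m+3)^{JD}e^{\pi J|\operatorname{Im}w|/2}.\tag{2.5}$$
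So there is $\epsilon_0>0$, independent of $k$, such that $\Phi$ converges for $\|s\|<\epsilon_0$. It is analytic in $(s,V,W)$ and grows at most exponentially along vertical lines.

### 2.3. Separating the sources from the sinks

Let $\sigma=f_0g_0$. Let $\partial_l$ be the derivative in $s$ in the direction $\big(\sigma^{-1}f_ig_j\mathbf 1(i\ge i_l,\,j\ge j_l)\big)_{i,j}$.

**Proposition 2.4.** *Let $s=(f_ig_j/\sigma)-\delta_{00}$, and suppose $\|s\|<\epsilon_0$. For $V,W$ on their contours,*
$$(-1)^M\partial_1\cdots\partial_M\Phi(s;V,W)=\frac{(\alpha_0\alpha'_0)[V]}{(\alpha_0\alpha'_0)[W]}\,\frac1{\Gamma(V,W)^2}\int XX'I\,\prod_idU_i\prod_jdU'_j.\tag{2.6}$$

*Proof.* Both sides depend only on the ratios $f_i/f_0$ and $g_j/g_0$, so take $f_0=g_0=1$. A **chain** is a sequence $V=U_{p+1}\le U_p\le\dots\le U_1$ in $V+\mathbb N^k$. Put $\phi_i=\alpha_i/\alpha_{i-1}$, and give a chain the weight
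$$\mathsf w(U)=\frac{\Gamma(U_1,W)}{\Gamma(V,W)}\prod_{i=1}^p\mathcal K(U_{i+1},U_i)\frac{\phi_i[U_i]}{\phi_i[V]}.$$
The first factor is a polynomial in $W$. Define $\mathsf w'(U')$ in the same way. We show that both sides of (2.6) equal
$$\sum_{U,U'}\mathsf w(U)\,\mathsf w'(U')\,I.\tag{2.7}$$

**Step 1: the left side.** First let $W=V+d$ with every $d_a\ge M$, and put $N=|d|$. Then $\mathsf w(U)=0$ unless $U_1\le W$. In that case its first factor is $\mathcal K(U_1,W)/\mathcal K(V,W)$.

Let $\mathcal A$ be the sum of $a_{\mathbf i'}\prod_lf_{i'_l}$ over words $\mathbf i'$ of length $N$ with $i'_l\ge i_l$ for all $l\le M$. Define $\mathcal B$ similarly from $b$, $g$ and $\mathbf j$. By (2.4),
$$\partial_1\cdots\partial_M\Phi=\frac{N!}{(N-M)!}\langle\mathcal A\mathcal B\rangle_{V,W}.$$
We claim that for every function $G(z_1,\dots,z_M)$,
$$\frac{N!}{(N-M)!}\langle G\mathcal A\rangle_{V,W}=(-1)^M\sum_U\mathsf w(U)\oint_V\frac{G\,A_{\mathbf i}}{\prod_lP_V(z_l)}.\tag{2.8}$$

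By Lemma 2.1 we may assume $i_1\ge\dots\ge i_M$. Consider the words $\mathbf i'$ with $n_i$ letters equal to $i$. Put $N_i=n_i+\dots+n_p$, and let $H$ be the function $a_{\mathbf i'}$ of the weakly decreasing such word.

A permutation of that word is allowed when, for each $l\le M$, position $l$ receives one of the first $N_{i_l}$ letters. We can sample an allowed permutation uniformly by shuffling the positions $[1,N_{i_1}]$, then $[2,N_{i_2}]$, and so on, and finally $[M+1,N]$. So these words contribute
$$(N-M)!\prod_i\frac{f_i^{n_i}}{n_i!}\prod_{l=1}^M(N_{i_l}-l+1)\ \Pi_{[M+1,N]}\Pi_{[M,N_{i_M}]}\cdots\Pi_{[1,N_{i_1}]}H$$
to $\mathcal A$. If $N_{i_l}<l$ for some $l$, the contributions to both sides of (2.8) vanish.

Move the projections onto $G$ using Lemma 2.1. On a path from $V$ to $W$, set $U_i=S_{N_i}$. By Lemma 2.2, the operator $(N_{i_l}-l+1)\Pi_{[l,N_{i_l}]}$ acts by integrating $z_l$ against $-P_{U_{i_l}}(z_l)/P_{S_{l-1}}(z_l)$. Apply this for $l=M,\dots,1$. Later projections leave $U_{i_l}$ fixed, because $N_{i_1}\le\dots\le N_{i_M}$. The result is $(-1)^M\oint_VGA_{\mathbf i}/\prod_l P_V(z_l)$.

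This expression depends on the path only through its chain. So does $H\prod_if_i^{n_i}$, which equals $\prod_i\phi_i[U_i]/\phi_i[V]$. The paths through a given chain have total normalized weight
$$\frac{\prod_in_i!}{N!}\cdot\frac{\prod_{i=0}^p\mathcal K(U_{i+1},U_i)}{\mathcal K(V,W)}.$$
Summing over chains proves (2.8).

Now $\mathcal B$ is symmetric in $z_{M+1},\dots,z_N$. On paths from $V$ to $W$ it therefore depends only on the first $M$ steps. Comparing the analogue of (2.8) for $\mathcal B$ with Lemma 2.2(i) shows that on these paths
$$\mathcal B=\sum_{U'}\mathsf w'(U')\frac{B_{\mathbf j}}{\prod_{l\le M}P_W(z_l)}.$$
Taking this function as $G$ in (2.8) gives (2.7).

For general $W$, the left side of (2.6) and the sum (2.7) are power series in $f_1,\dots,f_p,g_1,\dots,g_q$. Their coefficients are rational in $W$ and agree on the Zariski dense set $V+\{M,M+1,\dots\}^k$. Hence the two power series are equal.

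**Step 2: the right side.** Let $\operatorname{Re}w_a<c_1$ for all $a$, and likewise for the primed contours. Omit the loops. The factor $I$ is a polynomial in the tuples $U_i$ and $U'_j$.

Let $n_U(\eta)=\#\{a:\operatorname{Im}u_a\le\eta\}$. By Stirling's formula, for fixed $V,W$ the factor $|X|$ is at most a polynomial times
$$\exp\Big(-\frac\pi2\sum_i\int(n_{U_{i+1}}-n_{U_i})^2\Big).$$
The functions $n_U$ are integer valued. So the integrand decays exponentially, at a rate that does not depend on $V$ or $W$. In particular the integral is real-analytic in $f,g$.

Take $f_p/f_{p-1}$ small and close the contours of $U_p$ to the right. In each variable, away from the poles, the integrand is $O(|u|^C(f_p/f_{p-1})^{\operatorname{Re}u}e^{-\pi|\operatorname{Im}u|})$. The zeros of $1/\Gamma(U_p)$ prevent two variables from using the same sequence $v_a+\mathbb N$. The point $U_p=V+d$ contributes with coefficient $\mathcal K(V,V+d)$.

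For $0<\epsilon<1$ we have $|(z)_n|\le n!\,\epsilon^{-n}(1-\epsilon)^{-|z|}$. Together with (2.2), this lets us exchange the sum over $d$ with the remaining integrals. The required bound on $f_p/f_{p-1}$ does not depend on $V$. We may therefore repeat the argument for $U_{p-1},\dots,U_1$ and for the primed tuples.

This gives (2.7) when all successive ratios of the $f_i$ and of the $g_j$ are small. Analyticity in $f,g$ removes that restriction. Finally, continue analytically in $W$ to the line $\operatorname{Re}w=c_W$, avoiding the points of $V$. The coordinates of $W$ drag the contours along, and this produces the loops. ∎

## 3. A monotone approximation of the sheet

### 3.1. The beta polymer

Consider sites $(e,h)$ with $1\le e\le\ell$ and $1\le h\le L$. Each site carries an independent variable
$$B_{e,h}\sim\mathrm{Beta}(\beta_h-\rho_{e+h},\,\rho_{e+h}-\omega).$$
We assume that the $\beta_h$ are distinct modulo $\mathbb Z$, and that $\omega$ and the $\rho_e$ avoid $\beta+\mathbb N$. A walker at $(e,h)$ steps right with probability $B_{e,h}$ and otherwise steps up.

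Given the environment, let $Y(i,j)$ be the probability that a walker from $(1,i+1)$ reaches column $\ell+1$ without going above row $L-j$. Set
$$\mathsf a_i(z)=\prod_{h\le i}\frac{z-\beta_h}{z-\rho_{h+1}},\qquad\mathsf b_j(z)=\prod_{h>L-j}\frac{z-\beta_h}{z-\rho_{\ell+h}},\qquad\mathsf e(z)=\frac{\prod_{e=2}^{\ell+L}(z-\rho_e)}{(z-\omega)^\ell P_\beta(z)}.$$

**Proposition 3.1.** $\displaystyle\ \mathbb E\prod_{l=1}^NY(i_l,j_l)=\oint_\beta\mathsf a_{\mathbf i}\mathsf b_{\mathbf j}\prod_l\mathsf e(z_l)$.

*Proof.* We start with one site, with parameters $\beta,\rho,\omega$. Let $\mathsf c_1=z-\beta$ and $\mathsf c_0=z-\omega$. We claim that
$$\sum_{\mathbf u\in\{0,1\}^N}\mathbb E\big[(1-B)^{|\mathbf u|}B^{N-|\mathbf u|}\big]\,\mathsf c_{\mathbf u}=\prod_l(z_l-\rho).\tag{3.1}$$
The left side is fixed by every $T_l$. So both sides are symmetric, and both are affine in each variable. It therefore suffices to compare them at $z_l=\beta+x+l-1$ for all $x$.

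At these points every $T_l$ acts trivially. With $a=\beta-\rho$ and $b=\rho-\omega$, the claim becomes
$$\sum_j\binom Nj(a)_{N-j}(b)_j(x)_j(x+a+b+j)_{N-j}=(a+b)_N(x+a)_N.$$
This is the Pfaff–Saalschütz identity.

Attach to the site $(e,h)$ the function
$$(z-\omega)^{e-1}\prod_{h'<h}(z-\beta_{h'})\Big/\prod_{e'=2}^{e+h-1}(z-\rho_{e'}).$$
At $(1,i+1)$ this is $\mathsf a_i$. Run $N$ walkers in the same environment, one antidiagonal at a time. A walker waits at its source until its antidiagonal is reached, and it stops in column $\ell+1$.

At each stage a walker's site is determined by its height, and one step preserves the weak order of distinct heights. Replace $\mathsf a_{\mathbf i}$ in the integral by the word function of the current sites, ordered by height. Applying (3.1) at each occupied site shows that the expected value of the integral is the same at every stage.

If a walker reaches height $L+1$, give it label $1$ using Lemma 2.1. Then $z_1$ has no pole and the integral vanishes.

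Otherwise the walkers stop at heights $h_l$, and we must show that the integral is $\prod_l\mathbf 1(h_l\le L-j_l)$. Consider the product of $\mathsf b_j\mathsf e$ with the function at $(\ell+1,h)$. If $h>L-j$, it has no poles in $\beta$. If $h\le L-j$, all its poles are in $\beta$ and it is asymptotic to $1/z$.

If $\min h_l>L-\max j_l$, give label $1$ to a walker with maximal $j_l$. Again $z_1$ has no pole, and both sides vanish. Otherwise give label $N$ to a lowest walker, whose indicator is $1$. Then $z_N$ has no finite pole outside its contour. When $z_l$ or $z_{l+1}$ is infinite, $T_l$ becomes $s_l$. So the residue at infinity simply deletes walker $N$, and induction completes the proof. ∎

### 3.2. Two limits

We now choose the parameters. Let $L=r+n+r'$ and $\Theta=\sqrt{n/t}+1/2$. From bottom to top, the row parameters $\beta_h$ are

- $\gamma_r,\dots,\gamma_1$;
- $n$ generic points of $[-\Theta-n^{-2},-\Theta]$, for the **middle rows**;
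- $\gamma'_1,\dots,\gamma'_{r'}$.

Let $T=\sqrt{nt}+y_q-x_p$. For a large integer $\Lambda$, put $\ell=\lfloor2T\Lambda\rfloor$ and $\omega=-2\Lambda$. On the **corner** antidiagonals, set $\rho_{h+1}=\beta_h-1$ for $h\le r$ and $\rho_{\ell+h}=\beta_h-1$ for $h>r+n$. On the other $\ell+n-1$ antidiagonals, which form the **bulk**, set $\rho_e=-\Lambda$. Define
$$Y^\Lambda_{ij}=c_\Lambda\,Y(r-r_i,\,r'-r'_j),\qquad c_\Lambda=(n/t)^{n/2}e^{T/2}\,2^\ell\Lambda^{1-n}.$$
The functions in Proposition 3.1 for these sources and sinks are the $a_i,b_j$ of Section 2.2.

For independent Brownian motions $\mathsf B_h$, let $R_h(x,y)=\mathbf 1(x\le y)e^{\mathsf B_h(y)-\mathsf B_h(x)+\beta_h(y-x)}$. Compose these kernels over the middle rows and set
$$Z_n(x,y)=(n/t)^{n/2}\,(R_{r+1}*\cdots*R_{r+n})(x,\sqrt{nt}+y).$$
This is the O'Connell–Yor partition function, normalized so that its mean tends to the heat kernel. We use two known facts.

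- **(A)** $Z_n\to Z$ in finite-dimensional distributions on $\mathbb R^2$. See [GRSS, Theorem 3.9], and also [N, W]. Our $O(n^{-2})$ perturbation of the drifts changes $Z_n$ by a factor $1+o(1)$.
- **(B)** For a function $\mathsf f$, let
$$\mathcal M(\mathsf f)=\iint\frac{z_2-z_1}{z_2-z_1-1}\mathsf f(z_1)\mathsf f(z_2)\frac{dz_1dz_2}{(2\pi \mathrm i)^2},\qquad\operatorname{Re}z_1=-\tfrac32,\quad \operatorname{Re}z_2=\tfrac12.$$
Then $\mathbb EZ(x,y)^2=\mathcal M\big(e^{t(z+1/2)^2/2+(y-x)(z+1/2)}\big)$, see [BC14, Section 6].

**Lemma 3.2.** *As $\Lambda\to\infty$ and then $n\to\infty$, the matrix $Y^\Lambda$ converges in law to*
$$Y_{ij}=\iint K_i(dx)\,Z(x,y)\,K'_j(dy).$$
*Here $K_0\ge\dots\ge K_p$ and $K'_0\ge\dots\ge K'_q$ are finite random measures, and $K,K',Z$ are independent. In particular $0\le Y_{ij}\le Y_{00}$. Moreover,*
$$\mathbb EY_{ij}^2\le\mathcal M\Big(e^{t(z+1/2)^2/2+(y_q-x_p)(z+1/2)}\prod_{e\le r_i}\frac{z-\gamma_e+1}{z-\gamma_e}\prod_{e\le r'_j}\frac{z-\gamma'_e+1}{z-\gamma'_e}\Big).\tag{3.2}$$

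*Proof.* If necessary, continue each lattice path up column $\ell+1$ until it has crossed the bulk. Then the number of its bulk up-steps exceeds the number of its corner right-steps by $n-1$. So we can distribute $2^\ell\Lambda^{1-n}$ as a factor $2$ for each bulk step, $(2\Lambda)^{-1}$ for each bulk up-step, and $2\Lambda$ for each corner right-step.

In the corners, the weights $2\Lambda B$ converge to independent Gamma variables of shape $\beta_h-\rho_{e+h}$. The weights of corner up-steps converge to $1$.

In the bulk, $2B\to1$ uniformly in probability. To leading order, $\log 2B_{e,h}$ has mean $(\beta_h-\frac12)/2\Lambda$ and variance $1/2\Lambda$. By Donsker's theorem, products along row $h$ converge to $R_h(x,y)e^{-(y-x)/2}$. The sum over the positions of the up-steps is a Riemann sum, in which the continued paths are negligible. Therefore
$$Y^\Lambda_{ij}\to Y^n_{ij}=\iint K_i(dx)\,Z_n(x,y)\,K'_j(dy).$$

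Here $K_i$ is a sum over the paths of $r_i$ steps through the lower corner from source $i$. A path with $e$ right-steps contributes the product of its Gamma weights times $(R_{r-e+1}*\cdots*R_r)(x_p,x)\,dx$. For $e=0$ this measure is $\delta_{x_p}$. The measures $K'_j$ are built in the same way from the upper corner, and their law does not depend on $n$. Corner up-steps have weight $1$, which gives the monotonicity. The total masses have finite mean because $\gamma+\frac12<0$.

Proposition 3.1 and Fatou's lemma give $\mathbb E(Y^n_{ij})^2\le\mathcal M(\mathsf f_n)$, after we open the contours to vertical lines. Here $\mathsf f_n$ is the function in (3.2) with $e^{t(z+1/2)^2/2}$ replaced by
$$(n/t)^{n/2}e^{\sqrt{nt}(z+1/2)}\prod_{\text{middle }h}(z-\beta_h)^{-1}.$$
This converges to $e^{t(z+1/2)^2/2}$, and on both lines it is at most $C/(1+|z|^2)$.

The case $r=r'=0$ shows that $\mathbb EZ_n(x,y)^2$ is bounded uniformly in $n,x,y$, since $\operatorname{Re}(z_1+z_2+1)=0$. Given $K$ and $K'$, we may therefore replace the integral defining $Y^n_{ij}$ by an average over many independent sample points. The $L^2$ error is small uniformly in $n$. Fact (A) now gives $Y^n\to Y$, and Fatou's lemma gives (3.2). ∎

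### 3.3. One-point formulas

By Cauchy's determinant formula and its trigonometric version,
$$\mu(V,W):=\frac{\Gamma(V,W)\Gamma(W,V)}{\Gamma(V)\Gamma(W)}=\det\Big[\frac1{w_a-v_b}\Big]\det\Big[\frac\pi{\sin\pi(v_a-w_b)}\Big].$$
Let $F_*=F\alpha_0\alpha'_0$, and let $\varphi(u)=(\sigma c_\Lambda)^u\,\Gamma(u-\omega)^{-\ell}\prod_e\Gamma(u-\rho_e)$.

**Lemma 3.3.** *For every $\nu\in\mathbb N^J$,*
$$\lim_{n\to\infty}\lim_{\Lambda\to\infty}\sum_{d\in\mathbb N^L}\mathcal K(\beta,\beta+d)\frac{(\varphi\psi_\nu)[\beta+d]}{(\varphi\psi_\nu)[\beta]}=\sum_{k\ge0}\int\mu(V,W)\frac{(F_*\psi_\nu)[W]}{(F_*\psi_\nu)[V]}\,dW\,dV.$$
*Both limits are locally uniform in $\sigma$ for $|\arg\sigma|<1$.*

*Proof.* **Step 1: a determinant.** For a function $H$ with simple zeros at $\beta_1,\dots,\beta_L$, define
$$D(H)=\det\Big[\frac1{2\pi \mathrm i}\int_{\operatorname{Re}w=\beta_a-1/2}\frac\pi{\sin\pi(\beta_a-w)}\,\frac{H(w)\,dw}{H'(\beta_b)(w-\beta_b)}\Big]_{a,b=1}^L.$$
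Let $H_\Lambda(w)=\varphi(w)\psi_\nu(w)/\prod_h\Gamma(w-\beta_h)$. Its denominator has one more Gamma factor than its numerator, so we can close the contours to the right. By (2.2) and Cauchy's formula, $D(H_\Lambda)$ is the sum over $d$ in the lemma.

By Stirling's formula, a constant multiple of $H_\Lambda$ converges as $\Lambda\to\infty$ to
$$H_n(w)=\psi(w)\big(\sigma(n/t)^{n/2}\big)^we^{Tw^2/2}\prod_{\text{middle }h}\Gamma(w-\beta_h)^{-1},\qquad\psi=P_\gamma\psi_\nu.$$
To dominate the integrands, let $\eta=|\operatorname{Im}w|$ and compare each factor with its value at $\operatorname{Re}w$.

- The factor $(\Gamma(\Lambda+w)/\Gamma(2\Lambda+w))^\ell$ contributes at most $(1+\eta^2/9\Lambda^2)^{-\ell\Lambda/2}$. For $\eta\le\Lambda^{3/2}$ this is $O(e^{-c\eta^{4/3}})$.
- For larger $\eta$, the remaining factor $\Gamma(\Lambda+w)^{n-1}$ contributes $e^{-(n-1)(\pi/2-o(1))\eta}$. For real $\sigma$ the integrand is then $O(e^{-(\pi/2-o(1))\eta})$.

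Hence $D(H_\Lambda)\to D(H_n)$, locally uniformly for $|\arg\sigma|<1$.

Let $E(u)=(1+u)e^{-u+u^2/2}$. Up to a constant, the Weierstrass product gives
$$H_n(w)=\psi(w)\,\sigma^w\,e^{(-t/24+o(1))w+(y_q-x_p+o(1))w^2/2}\prod_bE(w/b).\tag{3.3}$$
Here $b$ runs over $-\beta_h+j$ for middle $h$ and $j\in\mathbb N$, and $\sum b^{-3}\to t/2$. Thus $H_n\to F_*\psi_\nu$ locally uniformly.

Truncate the product to $j<n'$, and call the result $H$. On a vertical line, $\log|E(w/b)|\le C(1+\eta^2)/b^3$ for large $b$. So $D(H)\to D(H_n)$ as $n'\to\infty$. It suffices to treat $H$, with $n'$ growing quickly with $n$.

**Step 2: a point process.** Take $\sigma>0$. The function $H$ is a polynomial times the exponential of a quadratic with positive leading coefficient. Its zeros are simple, and they form strings $\beta_h,\beta_h-1,\dots$. For each zero $\zeta$, define $\omega_\zeta$ by
$$\int_{\mathbb R} e^{w\lambda}\omega_\zeta(\lambda)\,d\lambda=\frac{H(w)}{H'(\zeta)(w-\zeta)}.$$
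The $\omega_\zeta$ are biorthogonal to the functions $e^{\zeta\lambda}$. They span a fixed Gaussian times the polynomials of degree less than the number of zeros. So $\det[e^{\zeta\lambda_j}]\det[\omega_\zeta(\lambda_j)]$ is a probability density on ordered configurations. This is GUE with an external source.

By Andréief's identity,
$$\mathbb E\prod_j\frac1{1+e^{\lambda_j}}=\det\Big[\int\frac{e^{\zeta\lambda}}{1+e^\lambda}\,\omega_{\zeta'}(\lambda)\,d\lambda\Big]_{\zeta,\zeta'}.$$
If $\zeta$ and $\zeta+1$ are both zeros, their rows sum to the unit vector at $\zeta$. So the determinant equals its principal minor on $\beta_1,\dots,\beta_L$. That minor is $D(H)$, because $\int e^{c\lambda}(1+e^\lambda)^{-1}d\lambda=\pi/\sin\pi c$ for $0<\operatorname{Re}c<1$.

Changing $\sigma$ translates the points by $\log\sigma$. Hence $|D(H)|\le1$ for $\operatorname{Re}\sigma>0$. By Vitali's theorem it is enough to prove convergence for $\sigma>0$.

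**Step 3: the limit.** Let $\mathcal L_k(d)=\mathbb E\sum\prod_ae^{d_a\lambda_{j_a}}$, where the sum is over distinct $j_1,\dots,j_k$. Inclusion-exclusion and Mellin inversion give
$$D(H)=\sum_k\frac{(-1)^k}{k!}\int_{\operatorname{Re}d_a=c_W-c_V}\mathcal L_k(d)\prod_a\frac\pi{\sin\pi d_a}\frac{\mathrm dd_a}{2\pi \mathrm i}.\tag{3.4}$$
Let $\mathcal C$ consist of the two rays from $c_V$ at angles $\pm2\pi/3$, oriented upwards. For real $d_a>0$,
$$\mathcal L_k(d)=\sum_{\zeta_1,\dots,\zeta_k}\det\Big[\frac{H(\zeta_a+d_a)}{H'(\zeta_b)(\zeta_a+d_a-\zeta_b)}\Big]=\int_{\mathcal C^k}\det\Big[\frac{H(v_a+d_a)}{H(v_b)(v_a+d_a-v_b)}\Big]\prod_a\frac{dv_a}{2\pi \mathrm i}.\tag{3.5}$$
The first equality is the determinantal formula for the correlation functions.

For the second, translate the contours to $-\infty$ one at a time, in small steps, keeping them within $\frac12\min d_a$ of each other. Only zeros of $H$ are crossed. Indeed, once $v_b=\zeta$ is fixed, column $b$ is entire and the poles of row $b$ lie to the right of the contours. The remaining integrals tend to $0$, since $H(v+d)/H(v)$ decays exponentially in $-\operatorname{Re}v$.

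For large $u$ within a bounded distance of $\mathcal C$,
$$\operatorname{Re}\frac d{du}\log E(u/b)=\frac{b\operatorname{Re}(u^2)+|u|^2\operatorname{Re}u}{b^2|b+u|^2}\le-\frac{c|u|^2}{b^2(b+|u|)}.$$
The sum over $b$ is at most $-c|u|\min(|u|,\Theta)$. So $|H(v+d)/H(v)|\le Ce^{-|v|}$ on $\mathcal C$, uniformly in large $n$.

Thus (3.5) converges to the same integral with $F_*\psi_\nu$ in place of $H$, where we can straighten $\mathcal C$ to a vertical line. Since $|\mathcal L_k(d)|\le\mathcal L_k(\operatorname{Re}d)$, Vitali's theorem extends the convergence to complex $d$. On the contours in (3.4), Hadamard's inequality gives $|\mathcal L_k|\le C^kk^{k/2}$, so we may pass to the limit there. Substituting $w_a=v_a+d_a$ and symmetrizing completes the proof. ∎

**Proposition 3.4.** *Decrease $\epsilon_0$ if necessary. For $\sigma>0$ and complex $s$ with $\|s\|<\epsilon_0$,*
$$\mathbb E\exp\Big(-\sigma Y_{00}-\sigma\sum_{i,j}s_{ij}Y_{ij}\Big)=\sum_{k\ge0}\int\mu(V,W)\frac{F_*[W]}{F_*[V]}\,\Phi(s;V,W)\,dW\,dV.$$
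*The series converges uniformly in $s$.*

*Proof.* The matrix $Y^\Lambda$ is bounded, so we may sum its moments. Proposition 3.1, (2.1) and (2.4) give
$$\frac1{m!}\mathbb E\Big[e^{-\sigma Y^\Lambda_{00}}\Big(-\sigma\sum s_{ij}Y^\Lambda_{ij}\Big)^m\Big]=\sum_{d\in\mathbb N^L}\mathcal K(\beta,\beta+d)\frac{\varphi[\beta+d]}{\varphi[\beta]}\Phi_m(s;\beta,\beta+d).\tag{3.6}$$

Lowering the source by one row multiplies $Y(i,j)$ by at least $1-B_{1,i}$, and lowering $j$ only increases it. Hence $Y^\Lambda_{ij}\le Y^\Lambda_{00}\prod_{h\le r}(1-B_{1,h})^{-1}$. Every moment of the last product stays bounded as $\Lambda\to\infty$. So the variable on the left of (3.6) is uniformly integrable, and after the first limit it is bounded. By Lemma 3.2, the left side converges to the same expression for $Y$.

On the right, apply Proposition 2.3 and note that $\Sigma$ acts as $\sigma\partial_\sigma$. By Lemma 3.3 the limit is
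$$\sum_k\int\mu(V,W)\,\frac{F_*[W]}{F_*[V]}\,\Phi_m\,dW\,dV.$$

It remains to sum over $m$. On the left this is allowed because $Y_{ij}\le Y_{00}$. On the right, each term is unchanged if we move the lines subject to (1.3). So take $c_W-c_V=1/(2J+2)$. Then $F_*(w)$ and $1/F_*(v)$ have Gaussian decay, and $|\mu|\le(Ck)^k$ by Hadamard's inequality. By Proposition 2.3 and (2.5), the $(k,m)$ term is at most
$$(C\|s\|)^m\,\big(C'\sqrt{m+1}\big)^k/k!,$$
where $C$ is the constant in Proposition 2.3. This is summable for small $\|s\|$. ∎

## 4. Convergence of the series

Each of the three choices (1.1), (1.4) and (2.3) fits the following setup. Attach the function $\phi_U=\alpha_i/\alpha_{i-1}$ to $U=U_i$, and $\phi_U=\alpha'_j/\alpha'_{j-1}$ to $U=U'_j$. Let $F_\circ=F\alpha_p\alpha'_q$. The part of (1.2) that factorizes over the coordinates is
$$\mathcal O=\frac{F_\circ[W]}{F_\circ[V]}\prod_U\frac{\phi_U[U]}{\phi_U[W]}.$$
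On bounded strips, $|F_\circ(x+\mathrm i\eta)|\asymp e^{-t(x-z_*)\eta^2/2}$.

We assume that on the strip $c_W-1\le x\le c_V+1$,
$$A^{-1}e^{-h_U(\eta)-\epsilon\eta^2}\le|\phi_U(x+\mathrm i\eta)|\le Ae^{-h_U(\eta)}.\tag{4.1}$$
Here the $h_U$ are even, vanish at $0$, and are nondecreasing on $[0,\infty)$. They satisfy $\sum_Uh_U'(\eta)\le\bar\tau\eta$ for $\eta\ge0$.

**Proposition 4.1.** *Suppose $\bar\tau<t(c_W-z_*)$. There is $\epsilon>0$, independent of $A$ and the $h_U$, such that (4.1) implies $|\mathcal T_k|\le Ce^{-\epsilon k^{5/3}}$. The constant $C$ is uniform over all data satisfying (4.1) with $f,g$ in a compact set. The integrands are dominated uniformly over such data. Both bounds persist if $f_i,g_j$ are given small complex arguments.*

The integrand has on the order of $k^2$ Gamma factors, so bounding them one at a time is useless. We show that their logarithm is nonpositive up to a small error. Repulsion among the coordinates of $W$ then beats the error.

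*Proof.* Translate so that $c_V=0$.

**Step 1: removing the loops.** Let $\Delta(U,U')=\det[1/(u_a-u'_b)]$ and $G(U,U')=\prod_{a,b}\Gamma(1+u_a-u'_b)$. Call the pairs $(U_{i+1},U_i)$ and $(U'_{j+1},U'_j)$ **edges**. They join the tuples into a cycle. By Cauchy's formula, the integrand of (1.2) is $\pm\mathcal O\,I\,\mathcal D\,\mathcal G$, where
$$\mathcal D=\prod_{\text{edges}}\Delta(U,U'),\qquad\mathcal G=\frac{G(W,V)}{G(V,W)}\cdot\frac{\prod_{\text{edges}}G(U,U')}{\prod_{\text{all tuples}}G(U,U)}.$$

Everything except $\mathcal D$ is symmetric within each tuple, and analytic inside the loops. So we may replace $\Delta(U_i,U_{i-1})/k!$ by $\prod_a(u_{i,a}-u_{i-1,a})^{-1}$ for $1\le i\le p$, and then evaluate the loops by residues.

Each index $a$ receives a **class** $j\in\{0,\dots,p\}$. For $i\le j$ we have $u_{i,a}=w_a$, and for $i>j$ the variable $u_{i,a}$ runs along its line. For each class $j<p$, symmetrize over its sequences $(u_{j+1,a},\dots,u_{p,a})$. This replaces $\prod(u_{j+1,a}-w_a)^{-1}$ by a Cauchy determinant divided by a factorial. Remove the primed loops in the same way. There are at most $C^k$ resulting terms, and we fix one.

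Place the lines for the $U_i$ and $U'_j$ within $k^{-3}$ of the imaginary axis, with gaps of at least $ck^{-3}$. Let $R=k^{0.52}$, and let $\delta<\min(z_*,1/8)$ be a small constant. Move the part of the $W$-contour with $|\operatorname{Im}w|<R$ to real part $\delta$, and join it to the rest by horizontal segments.

Call $w_a$ **near** if $|\operatorname{Im}w_a|<R$, and **far** otherwise. Let $S$ be the sum of the absolute imaginary parts of all coordinates of all tuples. Set
$$\mathcal H=\sum_a(\operatorname{Im}w_a)^2,\qquad\mathcal N=\sum_{l\in\mathbb Z}\#\{\text{near }w_a:l\le\operatorname{Im}w_a<l+1\}^2.$$
Let $\pi_U(v)=\sum_ae^{\mathrm iv\operatorname{Im}u_a}$, and define
$$\mathcal E=\sum_{\text{all tuples}}\int_0^1|\pi_U(v)-\pi_W(v)|^2\,\frac{dv}{v^2}.$$

**Step 2: the determinants.** Measure real parts from $\delta/2$ for a moment. For $\operatorname{Re}u_a<0<\operatorname{Re}w_b$, Gram's inequality gives
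$$|\Delta(U,W)|^2\le\det\Big[\frac{-1}{u_a+\bar u_b}\Big]\det\Big[\frac1{w_a+\bar w_b}\Big]\le\prod_a\frac1{4|\operatorname{Re}u_a|\operatorname{Re}w_a}\prod_{a<b}\Big|\frac{w_a-w_b}{w_a+\bar w_b}\Big|^2.$$
Apply this to the determinant of each class $j<p$. For class $p$, first expand $\Delta(V,U_p)$ along the columns of that class.

Each near pair in one class at distance at most $\delta$ gains a factor $2^{-1/2}$. By the Cauchy–Schwarz inequality there are at least $\delta\mathcal N/(4p+4)-k$ such pairs. All other entries are $O(k^3)$. So the rational part is at most
$$(C_\delta k)^{Ck}e^{-c\delta\mathcal N},\tag{4.2}$$
where $c$ does not depend on $\delta$.

**Step 3: the Gamma factors.** Move every variable horizontally to the imaginary axis, except the near $w_a$ and their copies. On the relevant strip, $|\Gamma'/\Gamma(1+z)|\le C\log(2+|z|)$. So $\log|\mathcal G|$ changes by at most $C(1+kn_{\rm far})\log(2+S)$, where $n_{\rm far}$ is the number of far variables.

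We have $n_{\rm far}\le\min(k,\mathcal H/R^2)$ and $R^2\gg k\log k$. Also $\log(2+S)\le\log(2k^3)+S/k^3$. So for any $\epsilon'>0$, the change is at most $\epsilon'(\mathcal H+S)+C_{\epsilon'}$.

Let $\chi(U,U')$ be the exponent of $G(U,U')$ in $\mathcal G$. Every row and every column of $\chi$ sums to zero. Malmsten's formula for $\log\Gamma$ therefore gives
$$\log|\mathcal G|=\int_0^\infty\operatorname{Re}\sum_{U,U'}\chi(U,U')\,p_U(-v)\,p_{U'}(v)\,\frac{dv}{v(e^v-1)},\qquad p_U(v)=\sum_ae^{vu_a}.$$
We have $p_U(v)=\pi_U+(e^{\delta v}-1)\nu_U$ and $p_U(-v)=\bar\pi_U+(e^{-\delta v}-1)\bar\nu_U$. Here $\nu_U$ is the part of $\pi_U$ that comes from near $w_a$ and their copies.

The terms without $\nu$ sum to $-\frac12\sum_{\text{edges}}|\pi_U-\pi_{U'}|^2$. In the mixed terms we may replace $\pi_U$ by $\pi_U-\pi_W$, because of the zero sums. So the double sum has real part at most
$$-c\sum_U|\pi_U-\pi_W|^2+C\delta^2v^2e^{2\delta v}\sum_U|\nu_U|^2.$$
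Finally,
$$\int_0^\infty e^{-v/2}|\nu_U|^2\,dv\le\sum_{\text{near }a,b}\frac C{1+|w_a-w_b|^2}\le C\mathcal N.$$
Hence, for the original variables,
$$\log|\mathcal G|\le-c\,\mathcal E+C\delta^2\mathcal N+\epsilon'(\mathcal H+S)+C_{\epsilon'}.\tag{4.3}$$
The constants $c,C$ do not depend on $\delta$. Fix $\delta$ so small that the term $C\delta^2\mathcal N$ costs at most half of the gain in (4.2). From now on constants may depend on $\delta$.

**Step 4: counting functions.** Let $N_U=n_U-n_W$, with $n_U$ as in the proof of Proposition 2.4. Its Fourier transform has modulus $|\pi_U-\pi_W|/|v|$. Take a probability density $\varrho$ with finite first moment whose Fourier transform is supported in $[-1,1]$. Then
$$\|N_U*\varrho\|_2^2\le C\mathcal E,\qquad\|N_U-N_U*\varrho\|_1\le Ck.$$
For an integer $j$ and a real $x$, we have $|j|\le4x^2+2|j-x|$. It follows that
$$\int_{-R}^R|N_U|\le C\big(\sqrt{R\mathcal E}+k\big),\qquad\int_{\mathbb R}|N_U|\le C(\mathcal E+k),\qquad S\le C(\mathcal H+\mathcal E+k).\tag{4.4}$$

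**Step 5: the remaining factors.** Put $h_V(\eta)=tz_*\eta^2/2$ and $\bar\eta=\min(|\eta|,R)$. Let $h$ be the sum of $h_V$ and all the other $h_U$. A coordinate $x+\mathrm i\eta$ of a tuple $U\ne W$ contributes at most $C-h_U(\bar\eta)$ to $\log|\mathcal O|$. For small $\epsilon$, a coordinate of $W$ contributes at most
$$C+h(\eta)-\tfrac t2x\eta^2+(p+q)\epsilon\eta^2\le C+h(\bar\eta)-c\eta^2.$$
For $|\eta|\le R$ this uses $x\ge\delta$. For $|\eta|>R$ it uses $x=c_W$ and the assumption on $\bar\tau$. Since $|h'_U|\le CR$ on $[-R,R]$, the first bound in (4.4) gives
$$\log|\mathcal O|\le Ck-c\mathcal H+CR\sum_U\int_{-R}^R|N_U|\le-c\mathcal H+\epsilon'\mathcal E+C_{\epsilon'}(R^3+Rk).\tag{4.5}$$

In $I$, let $z_l$ run over thin nested rectangles around the segments $j+\mathrm i[-S,S]$, $0\le j<l$. Every linear factor in the denominator is then bounded below by a constant. So
$$|I|\le(C+CS)^{Ck}\le(C_{\epsilon'}k)^{Ck}e^{\epsilon'S}.\tag{4.6}$$

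**Step 6: conclusion.** Combine (4.2)–(4.6) with $\epsilon'$ small. The integrand is at most
$$\exp\big(Ck^{1.56}-c(\mathcal N+\mathcal H+S)\big).$$
If at least half of the $w_a$ satisfy $|\operatorname{Im}w_a|\ge k^{1/3}/2$, then $\mathcal H\ge ck^{5/3}$. Otherwise $\mathcal N\ge ck^{5/3}$ by the Cauchy–Schwarz inequality. Integrating $e^{-cS}$ costs $C^k$, and $1.56<5/3$. This proves the bound.

Small arguments of $f_i,g_j$ multiply the integrand by at most $e^{cS/2}$. For fixed $k$, the same estimates with $k$-dependent constants hold on and between the old and new contours. This justifies the deformation. ∎

## 5. Proofs of the main theorems

*Proof of Theorem 1.3.* Let $Y$ be as in Lemma 3.2, and define $Q^Y_{ij}$ from $Y$ as $Q_{ij}$ was defined from $Z$. We first show that
$$\mathbb E\Big[e^{-Q^Y_{00}}\prod_lQ^Y_{i_lj_l}\Big]=\sum_k\mathcal T_k(\mathbf i,\mathbf j),\tag{5.1}$$
where $\mathcal T_k$ uses the functions (2.3).

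Suppose that $f_i/f_0$ and $g_j/g_0$ are small for $i,j\ge1$. Apply $(-1)^M\partial_1\cdots\partial_M$ to Proposition 3.4 and insert Proposition 2.4. This gives (5.1).

For the functions (2.3), each $\phi_U$ is an exponential divided by a polynomial with no zeros in the strip. So (4.1) holds with $h_U=0$ and $\bar\tau=0$. By Proposition 4.1, the right side of (5.1) is real-analytic in all positive $f,g$. So is the left side. Thus (5.1) holds for all positive $f,g$.

Now take $r_i=\lfloor\theta^2(x_i-x_p)\rfloor$ and $r'_j=\lfloor\theta^2(y_q-y_j)\rfloor$, and let every point of $\gamma$ tend to $-\theta$. The measures $K,K'$ depend continuously on $\gamma$, and Proposition 4.1 is uniform. So (5.1) and (3.2) persist.

Replace $f_i$ by $f_ie^{-r_i/\theta}$ and $g_j$ by $g_je^{-r'_j/\theta}$. The right side of (5.1) becomes $\sum_k\mathcal T^\theta_k$. The left side becomes the damped moment of
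$$\hat Y_{ij}=e^{-(r_i+r'_j)/\theta}\,Y_{ij}.$$
That moment is the expectation of a bounded continuous function on the nonnegative orthant. It therefore suffices to show that $\hat Y_{ij}\to Z(x_i,y_j)$ in $L^2$ as $\theta\to\infty$.

The corner weights now have mean $1$. By the description of $K_i$ in the proof of Lemma 3.2,
$$e^{-r_i/\theta}\int e^{-(x-x_p)(z+1/2)}\,\mathbb EK_i(dx)=e^{-r_i/\theta}\Big(1+\frac1{z+\theta}\Big)^{r_i}\longrightarrow e^{-(x_i-x_p)(z+1/2)}.$$
So $e^{-r_i/\theta}\,\mathbb EK_i\to\delta_{x_i}$ weakly, and similarly $e^{-r'_j/\theta}\,\mathbb EK'_j\to\delta_{y_j}$. The function $(x,y)\mapsto\mathbb E[Z(x,y)Z(x_i,y_j)]$ is bounded and continuous. Hence $\mathbb E[\hat Y_{ij}Z(x_i,y_j)]\to\mathbb EZ(x_i,y_j)^2$.

The middle expression in the last display is bounded on vertical lines, uniformly in $\theta$. So (3.2) and fact (B) give $\limsup\mathbb E\hat Y_{ij}^2\le\mathbb EZ(x_i,y_j)^2$. Expanding $\mathbb E(\hat Y_{ij}-Z(x_i,y_j))^2$ completes the proof. ∎

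*Proof of Theorem 1.2.* For the functions (1.4), $\phi_U$ is a fixed exponential times $[(1+u/\theta)e^{-u/\theta}]^{-r_U}$. Here $r_U\ge0$ and $\sum_Ur_U\le\tau\theta^2$. Suppose the strip in (4.1) lies in $|x|\le b$. There,
$$\log\big|(1+u/\theta)e^{-u/\theta}\big|=\tfrac12\log\Big(1+\frac{\eta^2}{(\theta+x)^2}\Big)+O(\theta^{-2}).$$
Take $h_U(\eta)=\frac{r_U}2\log(1+\eta^2/(\theta+b)^2)$. Replacing $\theta+b$ by $\theta+x$ increases this by $O(\eta^2/\theta)$. So for all large $\theta$, (4.1) holds with $\bar\tau=\tau$ and with $A$ independent of $\theta$.

Since $\tau<t(c_W-z_*)$, Proposition 4.1 applies uniformly in $\theta$. By dominated convergence, $\mathcal T_k^\theta\to\mathcal T_k$ and $|\mathcal T_k|\le Ce^{-ck^{5/3}}$. The limit in Theorem 1.3 can therefore be taken term by term. ∎

*Proof of Corollary 1.4.* We have $\sum\kappa_{ij}Q_{ij}=\sum(\sigma-s_{ij})Z(x_i,y_j)$. Apply Example 1.1 to the variables $\sigma Z(x_i,y_j)$, and expand the $M$th power. ∎

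## 6. Concluding remarks

**Wide grids.** When $\tau\ge t$ we have not removed the limit in $\theta$. Gaussian decay would require $c_W-c_V>1$, so the contours would cross the poles $w_a=v_b+1$. We expect a formula with additional residue terms, but Proposition 4.1 does not bound them.

**A single series.** Corollary 1.4 is an iterated series, and we do not claim that its two sums can be exchanged.

**Problem 6.1.** Sum over $M$ inside each $\mathcal T_k$, and take $t\to\infty$ in the result. By [W], the limit of the rescaled KPZ sheet is the Airy sheet.

**Several times.** The sheets over disjoint time intervals are independent, and they compose by integration. Our formulas therefore determine the law of the full space-time field, though only indirectly. Is there a damping factor that is solvable for several times at once?

## References

[ACQ] G. Amir, I. Corwin, J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Comm. Pure Appl. Math.* 64 (2011).

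[AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

[BC14] A. Borodin, I. Corwin. Macdonald processes. *Probab. Theory Related Fields* 158 (2014).

[BC17] G. Barraquand, I. Corwin. Random-walk in Beta-distributed random environment. *Probab. Theory Related Fields* 167 (2017).

[BCFV] A. Borodin, I. Corwin, P. Ferrari, B. Vető. Height fluctuations for the stationary KPZ equation. *Math. Phys. Anal. Geom.* 18 (2015).

[BG] A. Borodin, V. Gorin. Moments match between the KPZ equation and the Airy point process. *SIGMA* 12 (2016).

[BGW] A. Borodin, V. Gorin, M. Wheeler. Shift-invariance for vertex models and polymers. *Proc. Lond. Math. Soc.* 124 (2022).

[BK] A. Bufetov, S. Korotkikh. Observables of stochastic colored vertex models and local relation. arXiv:2011.11426.

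[BW] A. Borodin, M. Wheeler. Observables of coloured stochastic vertex models and their polymer limits. *Probab. Math. Phys.* 1 (2020).

[CQR] I. Corwin, J. Quastel, D. Remenik. Renormalization fixed point of the KPZ universality class. arXiv:1103.3422.

[D] D. Dauvergne. Hidden invariance of last passage percolation and directed polymers. arXiv:2002.09459.

[Di] E. Dimitrov. Two-point convergence of the stochastic six-vertex model to the Airy process. arXiv:2006.15934.

[DS] D. Dauvergne, F. Syed. Down-the-middle isometries for the Airy and KPZ sheets. arXiv:2609.26902.

[G] P. Galashin. Symmetries of stochastic colored vertex models. *Ann. Probab.* 49 (2021).

[GRSS] S. Groathouse, F. Rassoul-Agha, T. Seppäläinen, E. Sorensen. Jointly invariant measures for the Kardar–Parisi–Zhang equation. arXiv:2309.17276.

[IS] T. Imamura, T. Sasamoto. Determinantal structures in the O'Connell–Yor directed random polymer model. *J. Stat. Phys.* 163 (2016).

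[K] S. Korotkikh. Hidden diagonal integrability of $q$-Hahn vertex model and Beta polymer model. arXiv:2105.05058.

[KN] Y. Kajihara, M. Noumi. Multiple elliptic hypergeometric series: an approach from the Cauchy determinant. *Indag. Math.* 14 (2003).

[MQR] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.* 227 (2021).

[N] M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. arXiv:1609.00298.

[NZ] V.-L. Nguyen, N. Zygouras. Variants of geometric RSK, geometric PNG and the multipoint distribution of the log-gamma polymer. arXiv:1509.03515.

[O] N. O'Connell. Directed polymers and the quantum Toda lattice. *Ann. Probab.* 40 (2012).

[PS] S. Prolhac, H. Spohn. Two-point generating function of the free energy for a directed polymer in a random medium. *J. Stat. Mech.* (2011).

[SS] T. Sasamoto, H. Spohn. Exact height distributions for the KPZ equation with narrow wedge initial condition. *Nuclear Phys. B* 834 (2010).

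[W] X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
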